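\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\ftp}{\textsf{FTP}}
\newcommand{\bdst}{\textsf{BDST}}
\newcommand{\walk}{\mathsf{Walk}}
\newcommand{\nx}{\mathrm{next}}

\title{A Triple-Logarithmic Approximation for Freeze-Tag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Freeze-Tag problem}, one awake robot must wake $n$ sleeping robots in a metric space as quickly as possible, and every robot that has been woken may help. We give an $O(\log\log\log n)$-approximation for arbitrary metrics that runs in expected polynomial time. The best published ratio was $O(\sqrt{\log n})$. Our ratio also holds for minimum-diameter spanning trees with arbitrary degree bounds of at least three. Whether a constant ratio is possible remains open.

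The main step is to round a Sherali--Adams relaxation whose number of rounds is only polynomial in $\log\log n$. The rounding forgets most of its history, at moments chosen so that a data-processing inequality keeps different branches apart. To make the relaxation small, we filter the points one distance scale at a time. Either few points survive, or the survivors yield many disjoint groups of robots that can be combined directly.
\end{abstract}

\section{Introduction}

The Freeze-Tag problem (\ftp) was introduced by Arkin, Bender, Fekete, Mitchell and Skutella~\cite{ABFMS}. There are $n$ sleeping robots and one awake robot at given points of a metric space. An awake robot moves at unit speed and wakes another by reaching it. The objective is to minimize the \emph{makespan}, the time at which the last robot is woken.

After each wake-up two robots are free to move on, so a schedule is a binary spanning tree and its makespan is the depth of that tree. This ties \ftp\ to the \emph{bounded-degree minimum-diameter spanning tree} problem (\bdst), which models broadcasting when each node can forward a message to only a few others.

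Constant ratios are known for several special metrics, and it is a long-standing question whether one exists in general~\cite{ABFMS}. To our knowledge, the best published guarantee for general metrics is still the $O(\sqrt{\log n})$ of K\"onemann, Levin and Sinha~\cite{KLS}. We reduce it to $O(\log\log\log n)$. This falls short of a constant, and Section~\ref{sec:open} describes the obstacle that remains.

\subsection{Previous Techniques}

\textbf{Clustering solutions:} All distances are at most $2\,\opt$, so the number of awake robots can be doubled in time $2\,\opt$. This gives ratio $O(\log n)$. The algorithm of~\cite{KLS} first forms clusters of radius about $\opt/\sqrt{\log n}$. Doubling inside a cluster is cheap, and a large cluster, once awake, can serve many others at once. The ratio comes from balancing these two lengths of moves. An optimal schedule, however, may use moves of about $\log\log n$ different orders of magnitude.

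\textbf{Path-based linear programs:} Trees with degree constraints can be found from a linear program with a variable for each possible path from the root, by growing each branch at random given its entire past. Relaxations of this kind underlie algorithms for max-min allocation and degree-constrained arborescences~\cite{BCG,BR}. Their size is exponential in the number of edges on a path, and hence quasi-polynomial for a wake-up tree. If the past is simply forgotten, different branches may run into the same robots.

\subsection{Results, Techniques and Outline}

\begin{theorem}\label{thm:main}
There are $O(\log\log\log n)$-approximation algorithms for \ftp, and for \bdst\ with degree bounds at least three, in arbitrary metrics. They always meet this ratio and run in expected polynomial time.
\end{theorem}

We build schedules out of \emph{teams}, which are groups of robots that one visitor can wake and gather quickly. Section~\ref{sec:good} uses a minimum-cost flow to reduce \ftp\ to a local task: if there is a binary tree with $2^h$ nodes and depth $L$, find a team of size $2^{\Omega(h)}$ that takes time $O(L\log\log\log n)$.

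Section~\ref{sec:skeleton} extracts from any such tree a \emph{skeleton}, in which all nodes of a level behave alike. It also shows that greedy merging of teams increases $h$ by a factor $\mathrm{poly}(\log\log n)$ at an acceptable cost. This handles the smallest and the largest values of $h$.

The values in between need a linear program (Section~\ref{sec:spread}). It asks for a short random walk whose future position is hard to predict from its past. We turn a solution into a tree while remembering only $\mathrm{poly}(\log\log n)$ earlier positions. The idea is to forget at a moment when the current position is about as predictable as any later one will be. From such a moment on, branches that have separated rarely meet again.

This program has polynomial size only on small sets of points. The filtering procedure of Section~\ref{sec:filter} keeps the sets small by discarding, at each scale, the points that have no team nearby. It may discard parts of the unknown tree too. We control this loss by showing that even a sparse set of skeleton levels supports an unpredictable walk. Section~\ref{sec:bdst} derives the result for \bdst.

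\subsection{Related Work}

Arkin et al.~\cite{ABFMS} showed that \ftp\ is NP-hard to approximate below $5/3$ in weighted graphs, and gave approximation schemes for geometric instances of fixed dimension. A constant ratio is known for unweighted graphs with one robot per vertex~\cite{ABGHM}. Recent work includes a variant in which the robots must return~\cite{Ret}.

For max-min degree arborescences, Bamas and Rohwedder~\cite{BR} obtained ratio $\mathrm{poly}(\log\log n)$ in quasi-polynomial time, and this has recently been improved to a constant~\cite{GMMDA}. Bamas~\cite{Bamas} gave lift-and-project gaps for that problem. Our task has more slack, since we may lose a constant factor in the \emph{exponent} of the size of the tree.

Several of our tools are known. Cutting a tree into pieces and assigning the pieces by matching or flow is common in min-max routing~\cite{EGKRS}; G{\o}rtz et al.~\cite{GMNR} do this with piece sizes that depend on a level. Making a tree uniform by repeated pigeonholing is standard in geometric measure theory (see~\cite{Bourgain}). Our relaxation belongs to the hierarchy of Sherali and Adams~\cite{SA}. Rounding such relaxations by conditioning, with an entropy analysis, appears in~\cite{RT}. Pointwise information inequalities like ours are familiar from information-spectrum methods~\cite{Han}.

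\section{Model and Preliminaries}

The input consists of a set $V$ of $n$ sleeping robots, an awake robot $r$, and a metric $d$ on $V\cup\{r\}$, in which zero distances are allowed. We identify each robot with its starting point. We scale the diameter to $1$, so that $1/2\le\opt\le n$.

Logarithms are binary and $m=\lceil\log\log n\rceil$, so our goal is ratio $O(\log m)$. We assume that $n$ exceeds a suitable absolute constant; smaller instances are solved by enumeration.

A \emph{binary tree} is a rooted tree on distinct robots with at most two children per node. The \emph{depth} of a node is the $d$-length of its path from the root. An optimal schedule gives a binary tree $T^*$ on $V$ with all depths at most $\opt$: the children of $v$ are the next robots woken by $v$ and by the robot that woke $v$. An \emph{$(h,L)$-tree} is a binary tree with at least $2^h$ nodes, all of depth at most $L$.

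\begin{fact}\label{fact:split}
A binary tree with at least $K$ nodes can be partitioned into connected pieces of between $K$ and $3K$ nodes.
\end{fact}
\begin{proof}
A minimal full subtree with at least $K$ nodes has fewer than $2K$. Cut off such subtrees as long as at least $K$ nodes would remain.
\end{proof}

\section{Algorithm for \ftp}

\subsection{Good Families}\label{sec:good}

A \emph{cell} is a set of $m$ sleeping robots. Only one \emph{representative} of each cell will be used. The spare robots let us resolve overlaps at the very end.

\begin{definition}[Team]
A \emph{team} of \emph{size} $y$, \emph{center} $c$ and \emph{time} $\tau$ consists of $y-1$ disjoint cells and a plan specifying who visits which cells in which order. For every choice of representatives, the plan lets one awake robot starting at $c$ get all representatives woken, with all $y$ robots gathered at $c$ by time $\tau$.
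\end{definition}

The \emph{robots of a team} are all those in its cells, and its \emph{radius} is their largest distance from the center. A team can be \emph{trimmed} to any smaller size by repeatedly dropping a cell whose representative wakes nobody.

\begin{lemma}[Merging]\label{lem:merge}
Consider $(y^k-1)/(y-1)$ disjoint teams of size $y\ge2$ and time $\tau$, with centers within distance $R$ of a point $c$. Their cells form a team of size $y^k$, center $c$ and time $k(\tau+2R)$.
\end{lemma}
\begin{proof}
In each of $k$ rounds, every robot at $c$ goes to an unused team, executes its plan, and brings everyone back.
\end{proof}

\begin{definition}[Good Family]\label{def:good}
A family of disjoint teams in $S\subseteq V$ is \emph{good for $(h,L)$} if the following hold.
\begin{enumerate}
\item All teams have the same size $2^s$, where $\log m\le s\le h/16$ and $s=\Omega(h)$.
\item All teams have radius $O(L)$ and time $O(L\log m)$.
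\item Every $(h,L)$-tree in $S$ contains a robot of some team.
\end{enumerate}
\end{definition}

Such a team has fewer than $m2^s\le2^{2s}$ robots. We will build good families from other good families, but nested at most three deep, so all hidden constants are absolute.

\begin{theorem}\label{thm:good}
For every $S\subseteq V$, $L>0$ and integer $h$ with $16\lceil\log m\rceil\le h\le\log n$, a good family for $(h,L)$ in $S$ can be found in expected polynomial time.
\end{theorem}

We first show that this suffices.

\begin{lemma}\label{lem:suffices}
Theorem~\ref{thm:good} implies an $O(\log m)$-approximation for \ftp.
\end{lemma}

Let $K_0=2^{32\lceil\log m\rceil}$ and $K_i=K_{i-1}^2$, and let $p$ be the largest index with $K_p\le n$. Then $1\le p\le m$. For $i=1,\dots,p$, put $h_i=\frac12\log K_{i-1}$ and compute the teams of \emph{stage $i$} as follows. Start from $S=V$ and take the powers of two $L\in[1/n,4n]$ in increasing order. For each $L$, find a good family for $(h_i,L)$ in $S$ and remove its robots from $S$.

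\paragraph{A Cheap Flow.} Form a layered network with source $r$, followed by the teams of stages $p,p-1,\dots,1$ and a sink. Consecutive layers are completely joined. A team of stage $i$ has node capacity $3K_i^2$. An arc entering a team costs the distance between the two centers plus the time of the entered team; the source has center $r$. Arcs to the sink are free. We claim that $n$ units can be routed at cost $O(n\,\opt\log m)$.

Use Fact~\ref{fact:split} with $K=K_p$ to split $T^*$ into pieces of stage $p$. For $i=p,\dots,1$, split each piece of stage $i$ into \emph{children} of stage $i-1$, using $K=K_{i-1}$. For a child $P'$ of $P$, let $\delta(P')$ be the difference between the depths of their roots. Let $\bar\delta(P)$ be the average of $\delta(P')$ over the children of $P$, weighted by size.

If $P$ has stage $i\ge1$, the children with $\delta(P')\le2\bar\delta(P)$ contain at least half of $P$. So there are at least $K_{i-1}/6\ge2^{h_i}$ of them. Let $L_P$ be the least power of two that is at least $\max\{2\bar\delta(P),1/n\}$. Then $P$ contains an $(h_i,L_P)$-tree with the same root as $P$. This tree meets a stage-$i$ team $Z_P$ that was computed for some $L\le L_P$. The team $Z_P$ has time $O(L_P\log m)$, and its center is within $O(L_P)$ of the root of $P$.

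For each robot $v$, with pieces $P_p\supseteq\dots\supseteq P_0\ni v$, send one unit through $Z_{P_p},\dots,Z_{P_1}$. A team of stage $i$ has at most $K_i$ robots, so it meets at most $K_i$ pieces of that stage and its capacity is respected. The path of $v$ costs $O(\opt+\log m\cdot\sum_iL_{P_i})$. Averaged over $v$, the sum $\sum_i\bar\delta(P_i)$ equals the average of $\sum_i\delta(P_{i-1})$, which is at most $\opt$. This proves the claim.

\paragraph{From the Flow to a Schedule.} Compute an integral minimum-cost flow of value $n$ and decompose it into paths. Half of them cost $O(\opt\log m)$, and these reach at least $n/(6K_1^2)$ teams of stage $1$. Take a shortest-path tree from $r$ to those teams in the support of the flow. A node whose children have stage $i$ has $K_i^{O(1)}$ children. This follows from the capacities, or from $n<K_p^2$ in the case of the source.

Each robot lies in at most $m$ cells, one per stage, and each cell has $m$ robots. By Hall's theorem we can give all cells distinct representatives.

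Suppose that one awake robot stands at a node of the tree. It serves the children in rounds, in increasing order of arc cost. In each round, every robot at the node goes to an unserved child and executes its plan. One robot stays at the child and the others return. For children of stage $i$, a round multiplies the number of robots at the node by $K_i^{\Omega(1)}$, so $O(1)$ rounds suffice. If a child has arc cost $c$, each earlier round takes at most $2c$. Hence this child is served within time $O(c)$.

Thus at least $n/(6K_1^2)$ robots are awake at time $O(\opt\log m)$. Another $O(\log K_1)=O(\log m)$ doubling rounds, each of length at most $1\le2\,\opt$, wake the rest. This proves Lemma~\ref{lem:suffices}.

\subsection{Skeletons}\label{sec:skeleton}

Given $(h,L)$ and an even integer $u\le h/128$, we write
\[
H=\lfloor h/u\rfloor,\qquad \ell=64L/H,\qquad H'=\text{the power of two in }(H/4,H/2].
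\]
Let $T$ be an $(h,L)$-tree, and delete leaves until it has exactly $2^{uH}$ nodes. It is the only piece of \emph{rank} $0$. Each piece of rank $i<H$ is split into children of rank $i+1$ by Fact~\ref{fact:split}, with $K=2^{u(H-i-1)}$. The \emph{crown} of a piece consists of its nodes at depth at most $\ell$ below its root. A crown is \emph{large} if it has at least $2^{u/2}$ nodes, in which case it is a $(u/2,\ell)$-tree.

\begin{lemma}[Skeleton]\label{lem:skeleton}
Color the pieces with $q$ colors, where $48q(u+2)\le2^{u/8}$. There is a complete $2^{u/2}$-ary tree of pieces, with levels $0,\dots,H'-1$, in which the pieces of each level are disjoint and have one color. At least $H'/4$ levels $t\in[H'/2,H')$ are \emph{regular}, meaning that every piece on level $t$ satisfies the following.
\begin{itemize}
\item Its crown is large.
\item For each $t'\le t$, its root is within distance $(t-t')\ell$ of the root of its ancestor on level $t'$.
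\end{itemize}
\end{lemma}
\begin{proof}
The tree of all pieces has at least $2^{uH}/3$ leaves and at most $3\cdot2^u$ children per node. Give each edge a length equal to the difference in depth of the two roots, rounded up to a multiple of $L/H$. Root--leaf paths have length at most $2L$, so they show at most $\binom{3H}{H}\le8^H$ sequences of lengths. Keep only the leaves with the most frequent sequence of lengths and of colors in ranks below $H$.

Next process the ranks $i=H-1,\dots,0$. Classify the surviving nodes of rank $i$ by their number of surviving children, rounded down to a power of two. Keep the class $d_i$ that accounts for the most leaves, and keep exactly $d_i$ children of each of its nodes. Discard nodes with no leaves left. All surviving nodes of rank $i+1$ have equally many leaves, so this loses a factor of at most $2(u+2)$. In the end,
\[
\prod_{i<H}d_i\ \ge\ \frac{2^{uH}}{3\,(16q(u+2))^H}\ \ge\ 2^{7uH/8}.
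\]
Since $\log d_i\le u+2\le9u/8$, at least half of the ranks have $d_i\ge2^{u/2}$. Take the first $H'$ of them as the levels, starting from any one node. For each node, choose $2^{u/2}$ children, and below each child one descendant on the next level.

Let $\ell_t$ be the common rounded length from level $t$ to level $t+1$. For the last level, use the length of the edges to its children. Then $\sum_t\ell_t\le2L$. If $\ell_t\le\ell$, each crown on level $t$ contains the roots of $2^{u/2}$ children and is large. This fails for at most $2L/\ell$ levels.

The second condition can fail at $t$ only if $\ell_{t'}+\dots+\ell_{t-1}>(t-t')\ell$ for some $t'<t$. Take the largest such $t$, mark the levels in $(t',t]$, and repeat on the levels up to $t'$. This marks every failing level, and marks at most $2L/\ell$ levels in all. So at most $4L/\ell=H/16<H'/4$ levels fail either condition.
\end{proof}

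As a first use of skeletons, we show that greedy merging bridges a small range of scales.

\begin{lemma}[Amplification]\label{lem:amplify}
Suppose $u\ge32\lceil\log m\rceil$ and $H\le m^{O(1)}$. From a good family for $(u/2,\ell)$ in $S$ we can compute one for $(h,L)$ in polynomial time. If the new teams have size $2^s$, each is merged from at least $2^{3s/4}$ disjoint \emph{member} teams of size $2^{s/4}$. The members have time $O(L\log m)$ and centers within $O(L)$ of its center.
\end{lemma}
\begin{proof}
The given teams form generation $0$. Let them have size $2^{s_0}$, time $\tau_0$ and radius at most $R_0$, where $4\ell\le R_0=O(\ell)$. Put $s_i=4^is_0$ and $R_i=4^iR_0$.

To form generation $i+1$, look for a robot $x$ and $(2^{4s_i}-1)/(2^{s_i}-1)$ unused teams of generation $i$, each with a robot within distance $R_i$ of $x$. Merge them at $x$ with $k=4$, and repeat while possible. The new teams have size $2^{s_{i+1}}$, radius at most $R_{i+1}$ and time $\tau_{i+1}=4(\tau_i+4R_i)$.

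Return the generation $i$ for which $H'/8<4^i\le H'/2$. Its time is $4^i(\tau_0+4iR_0)=O(L\log m)$. As $H/32<4^i\le H/4$, the first two conditions of Definition~\ref{def:good} hold, and so does the statement about members.

For the third condition, take a skeleton (with one color) of any $(h,L)$-tree in $S$, and a regular level $t\ge H'/2$. For a node $Q$, let $C(Q)$ be the union of the crowns of its descendants on level $t$. We show by induction that $C(Q)$ meets a team of generation $i$ whenever $Q$ is on level $t+1-4^i$. For $i=0$ this holds because the given family is good.

A node $Q$ on level $t+1-4^{i+1}$ has $2^{(u/2)\cdot3\cdot4^i}\ge2^{6s_i}$ descendants on level $t+1-4^i$. A team of generation $i$ has at most $2^{2s_i}$ robots, so $C(Q)$ meets at least $2^{4s_i}$ such teams. All of $C(Q)$ lies within $4^{i+1}\ell\le R_i$ of the root of $Q$. Hence the merging cannot stop before it has used one of these teams.
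\end{proof}

\subsection{Spread Sequences}\label{sec:spread}

From now on let $b=m^7$.

\begin{definition}[Spread]
A random sequence $X_0,\dots,X_N$ in a finite metric space is \emph{spread} if $\Pr[X_t=v\mid X_0,\dots,X_j]\le2^{-b(t-j)}$ for all $j<t$ and all points $v$. Its \emph{length} is $\sum_td(X_{t-1},X_t)$.
\end{definition}

The following rounding theorem is proved in Appendix~\ref{app:round}.

\begin{theorem}\label{thm:round}
Let $U$ be a finite metric space, $1\le N\le2^m$, $\Lambda>0$ and $2\le B\le2^{b/10}$. There is a linear program of size $(2N|U|)^{O(m^6)}$ that is feasible whenever $U$ has a spread sequence $X_0,\dots,X_N$ of expected length at most $\Lambda$. If it is feasible, then in expected time polynomial in its size and in $B^N$ we can find a rooted tree with levels $0,\dots,N$ and labels in $U$ such that:
\begin{itemize}
\item There are at least $B^{N/2}/4$ leaves, and each node has at most $B$ children.
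\item On each level, the nodes with more than one child have distinct labels.
\item The labels along each root--leaf path form a sequence of length at most $4\Lambda$.
\end{itemize}
\end{theorem}

A random path down a skeleton is hard to predict. We need a similar walk when only a small fraction of the levels may be used.

\begin{lemma}[Sparse Levels]\label{lem:sparse}
In a complete $D$-ary tree, let $I$ be an interval of $\sigma$ levels, where $\sigma$ is a power of two. Let $Q$ be a node on level $\min I-\sigma$, and let $A\subseteq I$ have density $\theta=|A|/\sigma>0$. There is a random sequence of at least $\sigma/8$ descendants of $Q$, on a fixed sequence of levels from $A$, such that:
\begin{itemize}
\item For $i<j$, given the first $i$ terms, the $j$th term takes any value with probability at most $D^{-(j-i)/2}$.
\item The numbers of tree edges between consecutive terms sum to at most $272\,\sigma\,(1+\log(1/\theta))$.
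\end{itemize}
\end{lemma}
\begin{proof}
An \emph{itinerary} is a list of steps $(p_j,a_j)$, $j=1,\dots,M$, with $a_j\in A$ and $p_j<a_j$. Its walk starts at any descendant of $Q$ on level $a_1$. In step $j\ge2$ it climbs to level $\min\{p_j,a_{j-1}\}$ and descends to level $a_j$ through fresh uniformly random children. The \emph{cost} of the itinerary is the number of edges traversed. We construct by induction an itinerary for $I$ such that:
\begin{enumerate}
\item[(a)] $\sigma/8\le M\le\sigma$, and every $p_j\ge\min I-\sigma$.
\item[(b)] For $1\le x\le M$, one of the last $x$ steps has $p_j\le\max I-x$.
\item[(c)] For $1\le i<j\le M$, we have $a_j-\min\{p_{i+1},\dots,p_j\}\ge(j-i)/2$.
\item[(d)] The cost is at most $272M(1+\log(1/\theta))$.
\end{enumerate}
This suffices. By (a) the walk stays below $Q$. By (c), at least the last $(j-i)/2$ edges above the $j$th term were all chosen after step $i$.

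For $I=\{a\}$, use the single step $(a-1,a)$. Otherwise choose disjoint subintervals $J$ that cover $A$. If $\theta>1/2$, take the singletons of $A$. If $\theta\le1/2$, take the maximal dyadic subintervals in which $A$ has density at least $2\theta$; by maximality their density is below $4\theta$. In both cases $\sum|J|\ge\sigma/4$.

Go through these intervals in increasing order. If the itinerary for $J$ has $M_J$ steps, run it $\lfloor|J|/M_J\rfloor\le8$ times. In each run, lower the $p$-value of the first step to $\min J-|J|$. Then $J$ contributes between $|J|/2$ and $|J|$ steps, which gives (a).

The last $x$ steps contributed by $J$ either include the first step of a run or lie inside the last run. In both cases one of them has $p_j\le\max J-x$. The intervals after $J$ contribute at most $\max I-\max J$ steps, and (b) follows. The same argument shows that among the $x$ steps just before those of $J$, one has $p_j\le\min J-x$.

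Property (c) holds by induction if $i$ and $j$ are in the same run. Otherwise, let step $j$ belong to $J$, and let $x$ be the number of steps after $i$ and before those of $J$. Then $j-i\le x+|J|$. The left side of (c) is at least $|J|$, by the first step of the run of $j$. It is at least $x$ by the previous paragraph. This gives (c).

The first step of a run costs at most $4|J|$ if $p_j\le a_{j-1}$. Otherwise it enters $J$ from the previous interval and costs $a_j-a_{j-1}$; such steps cost at most $2\sigma$ together. So first steps cost at most $34\sigma\le272M$ in total. If $\theta>1/2$ there are no other steps. If $\theta\le1/2$, the others cost at most $272M(1+\log(1/(2\theta)))$ by induction. This gives (d).
\end{proof}

\subsection{Filtering Procedure}\label{sec:filter}

In this section $u=8b$ and $128u\le h\le(\log n)/m^7$, and $H,H',\ell$ are as in Section~\ref{sec:skeleton}. The procedure below either returns one team in $S$ or fails.

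\medskip\noindent\textbf{Step 1.} Use Lemma~\ref{lem:amplify} to compute a good family for $(u/2,\ell)$ in $S$, as in case~2 of the summary below. Call its teams \emph{sites}, and measure distances between sites by their centers. Sites have size $2^s$, with $s=\Omega(u)$ and $s\le u/32$. So each site has at most $2^{u/16}$ robots, and at least $2^m$ members of size $B:=2^{s/4}\le2^{b/10}$. Choose $\lambda=O(\ell)$ to be at least $\ell$ plus the largest radius of a site, and put $R_\sigma=6\sigma\lambda$.

\medskip\noindent\textbf{Step 2.} Let $U_{16}$ be the set of all sites. If some site has $2^h$ sites within distance $2R_{16}$, merge sites from among them with $k=\lfloor h/s\rfloor$ and return the result. Otherwise perform Steps 3 and 4 for $\sigma=16,32,\dots,H'/2$.

\medskip\noindent\textbf{Step 3.} For each $Z\in U_\sigma$, solve the program of Theorem~\ref{thm:round} on the sites of $U_\sigma$ within distance $R_\sigma$ of $Z$, with
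\[
N=\sigma/16,\qquad\Lambda=1100\,\sigma\lambda\lceil\log m\rceil .
\]
Let $U_{2\sigma}$ consist of those $Z$ for which it is feasible. For each of them, turn the resulting tree into a team centered at $Z$. Robots move down the tree from site to site. At a node of level $t$ with $y\ge2$ children, the arriving robot executes member number $t$ of that site, trimmed to size $y$. No member is used twice, by the second property of the tree. At the end all robots return to $Z$.

These teams have radius $O(\sigma\ell)$ and time $O(\sigma\ell\log m)$. Trim them to a common size $2^{s'}$, where $s'=\Omega(u\sigma)$ and $s'\le h$.

\medskip\noindent\textbf{Step 4.} Choose a maximal set $W\subseteq U_{2\sigma}$ with pairwise distances greater than $2R_\sigma$. The teams built for the sites of $W$ are disjoint. If some site has $2^h$ sites of $W$ within distance $6R_\sigma$, merge teams from among theirs with $k=\lfloor h/s'\rfloor$ and return the result.

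\medskip\noindent\textbf{Step 5.} If $U_{H'}$ is nonempty, return the team built for one of its sites in the last round. Otherwise fail.

\begin{claim}\label{cl:size}
The procedure runs in expected polynomial time. A team that it returns has size $2^{\Omega(h)}$, radius $O(L)$ and time $O(L\log m)$.
\end{claim}
\begin{proof}
We show that at the start of round $\sigma$, each $Z\in U_\sigma$ has at most $\sigma^h$ sites of $U_\sigma$ within distance $2R_\sigma$. Step 2 ensures this for $\sigma=16$. Suppose that Step 4 does not return. Each site of $U_{2\sigma}$ within $2R_{2\sigma}=4R_\sigma$ of $Z$ is within $2R_\sigma$ of a site of $W$, and that site is within $6R_\sigma$ of $Z$. There are therefore at most $2^h\sigma^h$ of them, as required.

Since $\sigma\le2^m$, every linear program has size $2^{O(hm^7)}=n^{O(1)}$. Also $B^N\le2^h\le n$.

A team returned in Step 4 has size at least $2^{h/2}$ and time $O(h/(u\sigma))\cdot O(\sigma\ell\log m)=O(L\log m)$. Its radius is $O(\sigma\ell)=O(L)$. Step 2 is the same calculation with $\sigma=1$. In Step 5 we have $\sigma=\Theta(H)$.
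\end{proof}

\begin{claim}\label{cl:success}
If $S$ contains an $(h,L)$-tree, the procedure does not fail.
\end{claim}
\begin{proof}
Assume that it reaches Step 5. To each piece with a large crown, assign a site that meets this crown. The center of that site is within $\lambda$ of the root of the piece. Color the piece by the number of rounds that its site survives, and give one extra color to the remaining pieces. This uses at most $m$ colors, so Lemma~\ref{lem:skeleton} applies.

Let $A_\sigma$ be the set of regular levels in $[H'/2,H')$ whose sites belong to $U_\sigma$. Then $|A_{16}|\ge H'/4$. Divide $[H'/2,H')$ into intervals of length $\sigma$, and let $I$ be one in which $A_\sigma$ has density at least $1/(4m)$. We show that all of $A_\sigma\cap I$ survives round $\sigma$.

Take a piece on one of these levels, let $Z$ be its site, and let $Q$ be its ancestor on level $\min I-\sigma$. Apply Lemma~\ref{lem:sparse} to $A_\sigma\cap I$ with $D=2^{u/2}$. Keep the first $N+1\le\sigma/8$ terms and replace them by their sites, which lie in $U_\sigma$. By regularity, these sites are within $4\sigma\ell+2\lambda\le R_\sigma$ of $Z$, and the sequence has length at most
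\[
272\,\sigma\ell\,(3+\log m)+2\lambda N\le\Lambda .
\]
A site is assigned to at most $2^{u/16}$ pieces of any level. So given the past, it occurs $x\ge1$ steps later with probability at most $2^{u/16-ux/4}\le2^{-bx}$. The sequence is spread, and hence $Z\in U_{2\sigma}$.

Each round therefore removes at most $H'/(8m)$ levels from $A_\sigma$. There are at most $m$ rounds, so at least $H'/8$ levels remain and $U_{H'}$ is nonempty.
\end{proof}

\paragraph{Summary of the Algorithm.} We prove Theorem~\ref{thm:good} in four cases.
\begin{enumerate}
\item For $h<2^{12}\lceil\log m\rceil$, put $s=\lceil\log m\rceil$. Take a maximal family of disjoint sets of $m(2^s-1)\le2^h$ robots of $S$, each inside a ball of radius $L$. By maximality, every $(h,L)$-tree meets one of the sets. A cell in such a ball is a team of size $2$ and time $2L$, so Lemma~\ref{lem:merge} makes each set a team of size $2^s$ and time $2sL$.
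\item For $2^{12}\lceil\log m\rceil\le h<1024b$, apply Lemma~\ref{lem:amplify} to case 1 with $u=32\lceil\log m\rceil$.
\item For $1024b\le h\le(\log n)/m^7$, run the filtering procedure. Trim its team to size $2^{\lfloor\varepsilon h\rfloor}$ for a small absolute constant $\varepsilon$, remove the robots of the trimmed team from $S$, and repeat until failure. The family is good by Claims~\ref{cl:size} and~\ref{cl:success}.
\item For larger $h$, apply Lemma~\ref{lem:amplify} to case 3 with $u=2\lfloor(\log n)/(256m^7)\rfloor$. Here $H=O(m^7)$.
\end{enumerate}
Lemma~\ref{lem:suffices} now gives Theorem~\ref{thm:main} for \ftp.

\section{Generalization for \bdst}\label{sec:bdst}

An instance of \bdst\ consists of a metric on $n$ points and an integer bound $B_v\ge3$ for each point $v$. We seek a spanning tree of minimum diameter in which each $v$ has degree at most $B_v$. We may assume $B_v\le n$. The following reduction completes the proof of Theorem~\ref{thm:main}.

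\begin{theorem}
From an instance of \bdst\ with optimum $\Delta$ we can construct an instance of \ftp\ with at most $n^2$ robots and optimum at most $\Delta$. Any schedule of makespan $M$ for it yields, in polynomial time, a feasible tree of diameter at most $2M$.
\end{theorem}
\begin{proof}
Pick any point $r$. Place the awake robot and $B_r-1$ sleeping robots at $r$, and $B_v-2$ sleeping robots at each other point $v$. Root an optimal tree at $r$. Once a point is reached, there are enough robots at it to send one to each child. So the optimal makespan is at most $\Delta$.

Conversely, take a schedule and order its arrivals by time, breaking ties consistently with causality. For each robot, draw a path from its starting point through the points other than $r$ that it is the first to reach. Every $v\ne r$ gets one incoming edge, from a point reached earlier, so these paths form a spanning tree. At $v\ne r$ there is at most one outgoing edge for the first visitor and one for each resident robot. Hence the degree is at most $B_v$, and the same bound holds at $r$. By the triangle inequality, the depth of each point is at most its first arrival time, which is at most $M$.
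\end{proof}

\section{Open Problems}\label{sec:open}

The main question is still whether \ftp\ has a constant-factor approximation in polynomial time. We lose $\log m$ at several places, but the loss that seems hardest to avoid is in Claim~\ref{cl:success}. There are about $m$ rounds of filtering, so each must tolerate sets of levels of density about $1/m$, and Lemma~\ref{lem:sparse} charges $\log m$ for these. It would also be interesting to derandomize Theorem~\ref{thm:round}, and to extend our result for \bdst\ to instances in which some points have degree bound one or two.

{\small
\begin{thebibliography}{99}
\bibitem{ABFMS} E.~Arkin, M.~Bender, S.~Fekete, J.~Mitchell and M.~Skutella. The Freeze-Tag problem: how to wake up a swarm of robots. \emph{Algorithmica} 46, 2006. Preliminary version in SODA 2002.
\bibitem{ABGHM} E.~Arkin, M.~Bender, D.~Ge, S.~He and J.~Mitchell. Improved approximation algorithms for the Freeze-Tag problem. SPAA 2003.
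\bibitem{Bamas} \'E.~Bamas. Lift-and-project integrality gaps for Santa Claus. SODA 2025.
\bibitem{BR} \'E.~Bamas and L.~Rohwedder. Better trees for Santa Claus. STOC 2023.
\bibitem{BCG} M.~Bateni, M.~Charikar and V.~Guruswami. MaxMin allocation via degree lower-bounded arborescences. STOC 2009.
\bibitem{Ret} N.~Bonichon, C.~Gavoille, N.~Hanusse, G.~Le Bouder, T.~Marc\'e and N.~Morawietz. Freeze-Tag with return. arXiv:2606.21985, 2026.
\bibitem{Bourgain} J.~Bourgain. The discretized sum-product and projection theorems. \emph{J. Anal. Math.} 112, 2010.
\bibitem{GMMDA} Constant-factor approximation for generalized max-min degree arborescence in quasi-polynomial time. arXiv:2612.27203, 2026.
\bibitem{EGKRS} G.~Even, N.~Garg, J.~K\"onemann, R.~Ravi and A.~Sinha. Min-max tree covers of graphs. \emph{Oper. Res. Lett.} 32, 2004.
\bibitem{GMNR} I.~L.~G{\o}rtz, M.~Molinaro, V.~Nagarajan and R.~Ravi. Capacitated vehicle routing with non-uniform speeds. arXiv:1012.1850, 2010.
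\bibitem{Han} T.~S.~Han. \emph{Information-Spectrum Methods in Information Theory}. Springer, 2003.
\bibitem{KLS} J.~K\"onemann, A.~Levin and A.~Sinha. Approximating the degree-bounded minimum diameter spanning tree problem. \emph{Algorithmica} 41, 2005.
\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
\bibitem{SA} H.~Sherali and W.~Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.} 3, 1990.
\end{thebibliography}}

\appendix
\section{Proof of Theorem~\ref{thm:round}}\label{app:round}

Put $g=m^2$, $\rho=4m^4$ and $\gamma=m^6$.

\paragraph{The Linear Program.} For each $A\subseteq\{0,\dots,N\}$ with $|A|\le m^6$, the program has a probability distribution $\mu_A$ on $U^A$. These distributions must agree on their common marginals and satisfy
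\begin{equation}\label{eq:spread}
\mu_{A\cup\{t\}}(x,v)\le2^{-b(t-\max A)}\mu_A(x)\qquad\text{for }0<|A|<m^6\text{ and }t>\max A .
\end{equation}
We also require $\sum_t\mathbb E_{\mu_{\{t-1,t\}}}[d(X_{t-1},X_t)]\le\Lambda$. The marginals of a spread sequence of expected length at most $\Lambda$ are a solution.

We treat a solution $\mu$ as a distribution of coordinates $X_0,\dots,X_N$. This is legitimate in any calculation that involves at most $m^6$ coordinates, counting those in the conditioning events. Ours involve only $O(m\rho)=O(m^5)$.

\paragraph{The Random Walk.} We generate outputs $x_0,\dots,x_N$ from left to right. Draw $x_0$ from $\mu$ and call $\walk(\nu,0,N)$, where $\nu$ is $\mu$ conditioned on $X_0=x_0$.

A call $\walk(\nu,a,z)$ outputs $x_{a+1},\dots,x_z$. Its \emph{block} is $[a,z]$, of length $w=z-a$. At certain times $s$, called \emph{restarts}, it forms a distribution $\nu_s$ by conditioning $\nu$. This conditioning is forgotten when the call returns.

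If $w\le\rho$, the block is \emph{short} and every $s\in[a,z)$ is a restart. Put $\nu_a=\nu$. Draw $x_{s+1}$ from $\nu_s$, and condition $\nu_s$ on it to get $\nu_{s+1}$.

If $w>\rho$, the block is \emph{long}. For $i=1,\dots,\rho$, \emph{slot $i$} consists of the integers in $(a+(i-1)w/\rho,\ a+iw/\rho]$. Independently pick a uniform \emph{grid time} $t_i$ in each slot, and put $t_0=a$. For $t>t_i$, define the \emph{score}
\[
S_i(t)=\max\bigl\{\,b(t-t_i),\ -\log\nu(X_t\mid X_{t_1},\dots,X_{t_i})\,\bigr\},
\]
which is a function of the values of the coordinates shown. For $0\le i\le\rho/4$, let $\nx(i)$ be the first index $i'\in[i+g,\rho]$ minimizing $S_i(t_{i'})$. Call $i$ \emph{rich} if $\nx(i)>i+\rho/4$. The first term of the score shows that
\begin{equation}\label{eq:rich}
\min_{i'\ge i+g}S_i(t_{i'})\ge bw/4\qquad\text{if $i$ is rich.}
\end{equation}

Next we define a list of indices called \emph{cuts}, which begins with $0$. If there is a rich index, let $i^*$ be the largest one, and add $i^*$ (unless it is $0$) and $i^*+g$. While the last cut $i$ is at most $\rho/4$, add $\nx(i)$. No such $i$ is rich, so the final cut lies in $(\rho/4,\rho/2]$. The \emph{pattern} consists of the cuts, together with $i^*$ if it exists. It is a function of $X_{t_1},\dots,X_{t_\rho}$ with at most $2^\rho$ values.

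The call draws a pattern from its distribution under $\nu$, and conditions $\nu$ on this pattern to get $\nu_a$. The restarts are the grid times of the cuts. For consecutive cuts $i<i'$, from left to right, it does the following.
\begin{enumerate}
\item Call $\walk(\nu_{t_i},t_i,t_{i'})$, and \emph{record} its last output as the value of $X_{t_{i'}}$.
\item Draw and record values of $X_{t_{i+1}},\dots,X_{t_{i'-1}}$ from $\nu_{t_i}$ conditioned on that value. These need not agree with the outputs at those times.
\item Condition $\nu_{t_i}$ on the newly recorded values to get $\nu_{t_{i'}}$.
\end{enumerate}
Finally it calls $\walk(\nu_{t_i},t_i,z)$ for the last cut $i$.

Every child block has length at most $3w/4$, and the last has length at least $w/2$. So long calls are nested at most $3m$ deep, and there are at most $2N$ calls.

\begin{claim}\label{cl:law}
Let $s$ be a restart of a call and $t\in(s,z]$. Given the history at that restart, $\nu_s$ is the joint law of $(x_{t-1},x_t)$ and the values that the call records before it outputs $x_t$. Given the history at the start of the call and its grid, the joint law of these and the pattern is $\nu$.
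\end{claim}
\begin{proof}
Use induction on the block length. The last output of each child has the law passed to that child. So every recorded value is drawn from the current conditional distribution, and the chain rule applies.
\end{proof}

In particular, the output sequence has expected length at most $\Lambda$.

\paragraph{Bad Times.} In a long call, evaluate $S_i(t)$ at the recorded grid values and the output $x_t$. Let $\zeta=2(g+1)w/\rho$. A time $t\in(a,z]$ is \emph{bad} for this call if one of the following holds.
\begin{enumerate}
\item[(B1)] The index $i^*$ exists and $t_{i^*}<t\le t_{i^*}+\zeta$.
\item[(B2)] The index $i^*$ exists, $t>t_{i^*}+\zeta$ and $S_{i^*}(t)<bw/4$.
\item[(B3)] Some cut $i'$ was added as $\nx(i)$, and we have $t>t_{i'}$ and $S_i(t)<S_i(t_{i'})$.
\end{enumerate}

\begin{claim}\label{cl:bad}
The expected number of times that are bad for some call is $O(N\log m/m)$.
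\end{claim}
\begin{proof}
Fix a long call and the history at its start. By Claim~\ref{cl:law}, the probability that $t$ is bad can be computed under $\nu$. There, by (\ref{eq:rich}) and the definition of $\nx$, either of (B2) and (B3) implies that $t$ \emph{undercuts} some cut $i\le\rho/4$. By this we mean that $t$ lies in a slot of index at least $i+g$ and that $S_i(t)<\min_{i'\ge i+g}S_i(t_{i'})$.

Pick an independent uniform \emph{test time} in each slot. For each $i\le\rho/4$, let $Y_i$ count the test times that undercut $i$. Condition on $t_1,\dots,t_i$, on the unordered pair of grid and test time in every later slot, and on the coordinates at all these times. The scores $S_i$ are then fixed, and independent fair coins decide which time of each pair is the test time.

Order the slots of index at least $i+g$ by the smaller of their two scores. If $Y_i\ge x$, then in each of the first $x$ slots the test time has the strictly smaller score. Thus $\Pr[Y_i\ge x]\le2^{-x}$, and so $\mathbb E[\max_iY_i]\le\log\rho+2$.

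At most $\rho/g+2$ cuts are at most $\rho/4$, and a slot has at most $2w/\rho$ times. So the expected number of bad times for this call is at most
\[
\zeta+\frac{2w}{\rho}\Bigl(\frac\rho g+2\Bigr)(\log\rho+2)=O\Bigl(\frac{w\log m}{m^2}\Bigr).
\]
The long blocks have total length at most $3mN$, and the claim follows.
\end{proof}

\paragraph{Information Inequalities.} Let $\mathcal H_j$ be the whole history up to and including the output of $x_j$. For $j<t$, put $D(j,t)=-\log P_{j,t}(x_t)$, where $P_{j,t}$ is the conditional law of $x_t$ given $\mathcal H_j$. For a restart $s$ of a call and $t\in(s,z]$, put $E_s(t)=-\log\nu_s(X_t=x_t)$.

\begin{claim}\label{cl:info}
With probability $1-o(1)$, the following hold for every call, every restart $s$ and every $t\in(s,z]$. In a long call we write $s=t_i$.
\begin{enumerate}
\item[(I1)] $E_s(t)\ge b(t-s)-\gamma$. In a long call, also $E_s(t)\ge S_i(t)-\gamma$.
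\item[(I2)] $D(j,t)\ge E_s(t)-\gamma$ for all $j\le s$.
\item[(I3)] In a long call, $E_s(t)\le S_i(t)+\gamma$.
\item[(I4)] In a long call, if $s'$ is the next restart and $s<j<s'<t$, then
\[
D(j,t)\ge D(j,s')+E_s(t)-E_s(s')-\gamma .
\]
\end{enumerate}
\end{claim}
\begin{proof}
Number the calls and restarts in order of occurrence, so that each is a stopping time. There are $O(N^4)=2^{O(m)}$ instances of these statements. It suffices to show that each fails with probability at most $2^{-\gamma/2}$.

For (I1), write $\nu_s$ as $\mu$ conditioned on values $y$ at times up to $s$ and on the event $\mathcal E$ that the enclosing calls have their drawn patterns. Let $\Theta=1/\mu(\mathcal E\mid y)$. By (\ref{eq:spread}), $\nu_s(X_t=v)\le\Theta\,2^{-b(t-s)}$ for every $v$.

Follow $\Theta$ through the conditionings that lead to $\nu_s$. It starts at $1$. When a further value $x$ is drawn from the current distribution, the new $\Theta$ has expectation
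\[
\sum_x\frac{\mu(x\mid\mathcal E,y)}{\mu(\mathcal E\mid y,x)}\le\sum_x\frac{\mu(x\mid y)}{\mu(\mathcal E\mid y)}=\Theta .
\]
Drawing a pattern multiplies the expectation by at most the number $2^\rho$ of patterns. So along the calls containing any fixed time, $\Theta\,2^{-\rho e}$ is a nonnegative supermartingale, where $e\le3m$ counts the patterns drawn. A union bound over the $N$ times shows that $\Theta\le2^\gamma$ throughout, except with probability $N2^{3m\rho-\gamma}$. The same argument inside one call, with $\nu$ in place of $\mu$, gives $\nu_s(X_t=v)\le2^\gamma\,\nu(X_t=v\mid X_{t_1},\dots,X_{t_i})$ at the recorded values. This proves (I1).

If $x$ has law $P$ and $P'$ is any distribution, then $\mathbb E[P'(x)/P(x)]\le1$. Hence $P'(x)\le2^\gamma P(x)$ except with probability $2^{-\gamma}$. Apply this at the restart, where $x_t$ has law $\nu_s$. Taking $P'=P_{j,t}$ gives (I2), and taking $P'=\nu(X_t=\cdot\mid X_{t_1},\dots,X_{t_i})$ gives (I3).

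For (I4), condition on $\mathcal H_j$, which determines $\nu_s$. After its current child returns, the call uses only the last output $x_{s'}$ of that child. So given $x_{s'}=x$, the output $x_t$ has law $\nu_s(X_t=\cdot\mid X_{s'}=x)$. Therefore
\[
\mathbb E\left[\frac{P_{j,t}(x_t)}{\nu_s(X_t=x_t)}\cdot\frac{\nu_s(X_{s'}=x_{s'})}{P_{j,s'}(x_{s'})}\right]
\le\sum_{x,v}\nu_s(X_{s'}=x,X_t=v)\,\frac{P_{j,t}(v)}{\nu_s(X_t=v)}\le1,
\]
and Markov's inequality gives (I4).
\end{proof}

\begin{claim}\label{cl:unpredictable}
If (I1)--(I4) hold and $t$ is bad for no call, then $D(j,t)\ge b(t-j)/5$ for all $j<t$.
\end{claim}
\begin{proof}
By (I1) and (I2), whenever $s$ is a restart of a block $[a,z]$ we have
\begin{equation}\label{eq:restart}
D(j,t')\ge b(t'-s)-2\gamma\qquad\text{for }j\le s<t'\le z .
\end{equation}
For any block $[a,z]$ and $j\in[a,z)$, it follows that
\begin{equation}\label{eq:end}
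D(j,z)\ge b(z-j)/2-2\gamma .
\end{equation}
To see this, take the deepest block that contains $j$ and ends at $z$. If it is short, apply (\ref{eq:restart}) with $s=j$. If it is long, apply (\ref{eq:restart}) at its last restart, which comes after $j$ and lies in its first half.

Now take the deepest block containing both $j$ and $t$. If $j$ is one of its restarts, (\ref{eq:restart}) suffices. Otherwise the block is long, and there are consecutive cuts $i<i'$ with $s=t_i<j<s'=t_{i'}<t$. There are three cases.

\emph{The cut $i'$ is $i^*$.} Since (B1) and (B2) fail, $S_{i^*}(t)\ge bw/4$. Then (I1) and (I2) give $D(j,t)\ge b(t-j)/4-2\gamma$.

\emph{The cuts are $i^*$ and $i^*+g$.} Here $s'-s\le\zeta/2$, while $t-s>\zeta$ because (B1) fails. So $t-s'\ge(t-j)/2$, and (\ref{eq:restart}) at $s'$ gives $D(j,t)\ge b(t-j)/2-2\gamma$.

\emph{The cut $i'$ was added as $\nx(i)$.} Since (B3) fails, $S_i(t)\ge S_i(s')$. By (I1) and (I3), $E_s(t)-E_s(s')\ge-2\gamma$. Then (I4) and (\ref{eq:end}) give $D(j,t)\ge b(s'-j)/2-5\gamma$. Also $D(j,t)\ge b(t-s')-2\gamma$ by (\ref{eq:restart}). The larger of these bounds is at least $b(t-j)/3-5\gamma$.

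In all cases $D(j,t)\ge b(t-j)/4-5\gamma\ge b(t-j)/5$, as $b\ge100\gamma$.
\end{proof}

\paragraph{Completing the Proof.} Label a complete $B$-ary tree with levels $0,\dots,N$ by running the walk with branching: after each output, make $B$ copies of the history and continue them independently. Call a node \emph{clean} if no other node on its level has the same label.

Condition on the history along one root--leaf path. Fewer than $B^{t-j}$ nodes of level $t$ leave this path at level $j$. Each of them has the label $x_t$ with probability $2^{-D(j,t)}$. Under the hypotheses of Claim~\ref{cl:unpredictable}, the node of the path on level $t$ is therefore unclean with probability at most
\[
\sum_{j<t}B^{t-j}\,2^{-b(t-j)/5}\le2^{1-b/10}.
\]
By Claims~\ref{cl:bad} and~\ref{cl:info}, the path has at most $N/8$ unclean internal nodes in expectation. Call a leaf \emph{useful} if its path has at least $N/2$ clean internal nodes and length at most $4\Lambda$. By Markov's inequality, each leaf is useful with probability at least $1/2$.

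Prune the tree by keeping just one uniformly random child of each unclean internal node. Then descend from the root through uniformly random remaining children. Averaged over the pruning, this reaches a uniform leaf of the original tree, independently of the labels. So it reaches a useful leaf with probability at least $1/2$.

It follows that, with probability at least $1/3$ over the labels and the pruning, the descent ends at a useful leaf with probability at least $1/4$. It reaches any particular useful leaf with probability at most $B^{-N/2}$. In this event the pruned tree has at least $B^{N/2}/4$ useful leaves.

Keep only the paths to these leaves. Every node that still has several children is clean, so the tree has all three required properties. Success is easy to check, and at most three attempts are needed in expectation. This proves Theorem~\ref{thm:round}.

\end{document}
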